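\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\numberwithin{equation}{subsection}

\newcommand{\ra}{\rightarrow}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\Af}{{\mathbb A}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{The Gromov-Witten/Pairs Descendent Correspondence for All Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the correspondence between the descendent Gromov-Witten and stable pairs theories of a nonsingular projective threefold $X$ relative to a nonsingular divisor $D$, in the form conjectured by Pandharipande and Pixton. No positivity is assumed, and odd classes are allowed. For empty $D$ this is the descendent MNOP conjecture for stable pairs.
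\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $X$ be a nonsingular complex projective threefold and let $D\subset X$ be a nonsingular divisor, possibly empty or disconnected. Fix a nonzero class $\beta\in H_2(X,\ZZ)$ and a partition $\mu$ of $\beta\cdot D$ weighted by cohomology classes of $D$. To an insertion
\[ \tau=\tau_{\alpha_1-1}(\gamma_1)\cdots\tau_{\alpha_n-1}(\gamma_n),\qquad \alpha_i\ge1,\quad \gamma_i\in H^*(X,\mathbb Q), \]
one attaches two series:
\begin{itemize}
\item The series $\mathsf Z'_{\mathsf{GW}}(X/D;u\,|\,\tau\,|\,\mu)_\beta$ counts relative stable maps, with weight $u^{2g-2}$. The domain may be disconnected, but no connected component is contracted. Here $\tau_k(\gamma)$ means $\psi^k\mathrm{ev}^*\gamma$.
\item The series $\mathsf Z_{\mathsf P}(X/D;q\,|\,\tau\,|\,\mu)_\beta$ counts relative stable pairs $\cO\ra\mathcal F$, with weight $q^{\chi(\mathcal F)}$. Here $\tau_k(\gamma)$ is the integral of $\mathrm{ch}_{k+2}(\mathcal F)\gamma$ along the threefold, and $\mu$ is read in the Nakajima basis.
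\end{itemize}

To compare them, Pandharipande and Pixton (\cite{PP1}) constructed a universal matrix $\wt{\mathsf K}_{\alpha,\hat\alpha}\in\mathbb Q[i,c_1,c_2,c_3]((u))$, indexed by nonempty partitions and zero unless $|\hat\alpha|\le|\alpha|$. Substitute the Chern classes of $T_X(-\log D)$ for the $c_j$, and put
\begin{equation}\label{bar}
\overline\tau=\sum_{\Pi}\pm\prod_{I\in\Pi}\ \sum_{\hat\alpha}\tau_{\hat\alpha}\Big(\wt{\mathsf K}_{\alpha_I,\hat\alpha}\prod_{i\in I}\gamma_i\Big).
\end{equation}
The first sum is over set partitions of $\{1,...,n\}$, and the sign comes from reordering odd classes. If $\hat\alpha$ has length $l$, then $\tau_{\hat\alpha}(\gamma)$ stands for $l$ markings carrying $\prod\psi_j^{\hat\alpha_j-1}$ and the pullback of $\gamma\cdot[\wt\Delta]$. Here $\wt\Delta$ is the small diagonal in the configuration space $X_D^{[l]}$ of Kim and Sato (\cite{KS}). Let $d_\beta=\int_\beta c_1(T_X)$.

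\begin{Thm}\label{main}
For all $X$, $D$, $\beta$, $\mu$ and $\tau$:
\begin{enumerate}
\item The series $\mathsf Z_{\mathsf P}(X/D;q\,|\,\tau\,|\,\mu)_\beta$ is the expansion of a rational function of $q$.
\item Under the substitution $-q=e^{iu}$,
\[ (-q)^{-d_\beta/2}\,\mathsf Z_{\mathsf P}(X/D;q\,|\,\tau\,|\,\mu)_\beta
=(-iu)^{d_\beta+\ell(\mu)-|\mu|}\,\mathsf Z'_{\mathsf{GW}}(X/D;u\,|\,\overline\tau\,|\,\mu)_\beta . \]
\end{enumerate}
\end{Thm}

We deduce this from a statement about families, whose terms are defined in subsection \ref{families}.

\begin{Thm}\label{family}
For every nodal family of quasi-projective threefolds with boundary, both assertions of Theorem \ref{main} hold in the Borel-Moore homology of every open subset of finite type of the space of cycles.
\end{Thm}

Theorem \ref{main} proves Conjectures 1--4 of \cite{PP2}, which go back to \cite{MNOP} and \cite{PT}. For primary insertions, the correspondence was proved for local curves in \cite{BP, OP} and for toric threefolds in \cite{MOOP}; see \cite{MPT} for the passage to pairs. Pardon (\cite{Par}) proved it for primary insertions when $-K_X$ is nef and $D$ is empty, and Maulik and Ranganathan (\cite{MR2}) for toric pairs. With descendents, Pandharipande and Pixton treated toric threefolds (\cite{PP1}), and then even classes on Fano and Calabi-Yau complete intersections in products of projective spaces, together with certain relative geometries (\cite{PP2}). Anderson and Joyce (\cite{AJ}) proved rationality for superpositive curve classes. Conjectures for families are formulated in \cite{Pan}.

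\medskip

The proof is an induction on the singularities of a cycle. Let $S$ be the locus of the most singular cycles. We enlarge the family by a parameter $t$, so that at $t=0$ the worst points and curves of a cycle move into bubbles. In the enlarged family the worst locus is $S\times[\Af^1/\Gm]$. By induction, the difference of the two theories is supported there, so it is a polynomial in the equivariant parameter. The degeneration formula and the toric case show that a monic polynomial annihilates it. Hence it vanishes.

Several ideas are borrowed. Comparing the theories on the space of cycles, and the dimension count of subsection \ref{local}, come from Pardon (\cite{Par}), following Ionel and Parker (\cite{IP}). Moving singular points of curves into the bubbles of \cite{FM} is the idea of unramified maps (\cite{KKO}), which was developed into a wall-crossing by Nesterov (\cite{Ne}). Our centers are modeled on weighted resolution (\cite{ATW}), and their moduli on Kresch's deformation space (\cite{Kr}). The final cancellation is the Atiyah-Bott argument (\cite{AB, HL}).

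\subsection{Notation}\label{notation}
\begin{itemize}
\item Stacks are algebraic, of finite type over $\CC$, with affine stabilizers. We write $H(Y)$ for Borel-Moore homology with complex coefficients (\cite{Kh}). It does not change under universal homeomorphisms, and we give spaces of cycles their seminormal structure.
\item Let $\Theta=[\Af^1/\Gm]$, with coordinate $t$ and $H^*(\Theta)=\CC[h]$. For $Y$ over $\Theta$, let $Y_0$ be the locus $t=0$.
\item The field $\KK=\CC(\sqrt{-q})$ embeds in $R=\CC((u))\times\CC((\sqrt{-q}))$ by $\sqrt{-q}\mapsto(e^{iu/2},\sqrt{-q})$. An element of $H(Y)\otimes R$ is {\em good} if it lies in $H(Y)\otimes\KK$. Its {\em defect} is its image in the $\KK$-vector space $H(Y)\otimes(R/\KK)$.
\end{itemize}

\section{Proof of Main Theorems}

Four technical lemmas are deferred to subsection \ref{lemmas}.

\subsection{Nodal Families and Their Invariants}\label{families}

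A {\em nodal family} is a flat morphism $\cX\ra B$ with a relatively ample line bundle and a divisor $\mathcal D$, the {\em boundary}, which is \'etale locally $Q\times\Af^2$. Here $Q$ is one of:
\begin{itemize}
\item the line $\Af^1_B$, with coordinate $x$;
\item the same line, with boundary $x=0$;
\item the curve $x_+x_-=s$, where $s\in\cO_B$.
\end{itemize}
Accordingly we speak of interior points, boundary points and nodes. The nodes form the {\em double locus}, along which we fix an order of the two branches. The pair of coordinates on $\Af^2$ is denoted by $y$. Fibers need not be proper or connected. Unless we say otherwise, $B$ is integral and the general fiber is nonsingular.

A {\em cycle} is an effective one-cycle with proper support in a fiber, subject to two conditions. It has no component in the boundary or the double locus, and its intersections with the double locus on the two branches agree. Cycles form a locally closed subset of a relative Chow variety. The letter $U$ always denotes an open substack of finite type in the space of cycles. For a sequence $\mu=(\mu_1,...,\mu_\ell)$ of positive integers put
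\[ U^\mu=\Big\{(z,y_1,...,y_\ell)\in U\times_B\mathcal D^\ell\ \Big|\ z\cdot\mathcal D=\sum\mu_jy_j\Big\}. \]

Call the family {\em labeled} if, locally on $B$ and compatibly, the boundary and the double locus are divided into open and closed parts, and a single $s$ serves along each part of the double locus. For a labeled family over an arbitrary base, one inserts chains of $\PP^1$-bundles along each part. These expansions form a stack flat over $B$. Over it lie the spaces of stable maps (\cite{Li1, Li2, Ki}) and stable pairs (\cite{LW, MPT}), with their relative perfect obstruction theories.

The references treat one pair or one degeneration. They work over the stack of expansions, however, and we expand the parts independently, so the constructions apply here. Properness of the target serves only to find the limit of a curve. Once the limit cycle is given, the valuative criterion takes place near its support. Thus for fixed genus or Euler characteristic the moduli spaces are proper over $U$.

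Let $\tau$ be an insertion with even classes $\gamma_i\in H^*(\cX)$. Define $\overline\tau$ by (\ref{bar}), using the relative logarithmic tangent bundle $T^{\log}$ and the diagonal of the smooth locus of the universal expansion. Put $d=\int_zc_1(T^{\log})+|\mu|$. For $b\in H(B)$ we form two series in $H(U^\mu)$.
\begin{itemize}
\item Cap the virtual pullback of $b$ to the space of maps with $\overline\tau$, push forward, and multiply by $(-iu)^{d+\ell-|\mu|}$.
\item Cap the virtual pullback of $b$ to the space of pairs with $\tau$. Intersect with $1/\prod\mu_j$ times the Nakajima correspondence in $\mathrm{Hilb}(\mathcal D/B)\times_B\mathcal D^\ell$, push forward, and multiply by $(-q)^{-d/2}$.
\end{itemize}
Together they form an element $Z(\cX;\tau)^\mu\cap b\in H(U^\mu)\otimes R$. We omit $b$ when it is $[B]$, and often omit $\tau$ and $\mu$. We use the following standard properties.

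\begin{itemize}
\item[(a)] The operation $Z(\cX)\cap$ is a bivariant class, compatible with base change.
\item[(b)] The class of a disjoint union is the product of the classes, summed over the distributions of the factors of $\tau$.
\item[(c)] Suppose $s=0$ identically along a part $D$ of the double locus. Let $\cY$ be obtained by separating the branches along $D$, both copies of which are added to the boundary. Then
\[ Z(\cX)^\mu=\sum_\rho\frac{(-1)^{\ell(\rho)}\prod\rho_j}{\ell(\rho)!}\ \mathrm{gl}_*\Delta^!Z(\cY)^{\mu,\rho,\rho}, \]
where $\Delta$ is the diagonal of $D^{\ell(\rho)}$ and $\mathrm{gl}$ glues the cycles.
\end{itemize}
Property (c) is the degeneration formula for virtual classes (\cite{Li2, LW}). For pairs one also uses the Nakajima decomposition of the diagonal of the Hilbert scheme, which is an identity of cycles over the symmetric product (\cite{dCM}). Our normalization makes the coefficients the same in both theories.

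A {\em labeled model} of a nodal family $\cX\ra B$ consists of a proper birational morphism $B'\ra B$ and a labeled family obtained from $\cX\times_BB'$ by inserting chains of $\PP^1$-bundles in special fibers. Its space of cycles over $U$ is $U\times_BB'$.

Labeled models exist. After resolving $B$, each $s$ is a unit times a monomial $t_1^{n_1}\cdots t_k^{n_k}$ in the equations of the components $E_i$ of a simple normal crossing divisor. Blow up $(x_+,t_1^{n_1})$, and so on in order. The node becomes a chain of nodes with parameters $t_i^{n_i}$, which we label by $(i,n_i)$.

Define $Z(\cX)$ by pushing forward from a labeled model. By Lemma \ref{indep} the choice does not matter. The precise meaning of Theorem \ref{family} is that {\em $Z(\cX;\tau)^\mu$ is good for all $\cX$, $U$, $\tau$ and $\mu$.}

Let $\sigma$ be a nonzero section of a line bundle on $B$. Let $E$ be nonsingular, connected and proper over $\{\sigma=0\}$. We call the normalization of $\cX\times_BE$, with the separated double locus added to the boundary, a {\em cut} of $\cX$ along $\sigma=0$.

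\begin{Prop}\label{cut}
The class $\sigma^!Z(\cX)$ is a linear combination of classes $\mathrm{gl}_*\Delta^!Z(\cY)$, where the $\cY$ are cuts along $\sigma=0$.
\end{Prop}

\begin{proof}
In the model above, arrange that the divisor of $\sigma$ is a combination of the $E_i$. Restrict to $E_i$ by (a), and apply (c) to the parts labeled $(i,n)$. The resulting family is a labeled model of the cut over $E_i$.
\end{proof}

We will need the following toric cases.

\begin{Thm}\label{toric}{\em(\cite{PP1, PP2})}
With arbitrary descendents and boundary conditions, the following invariants, localized for the three-dimensional torus, are good.
\begin{enumerate}
\item Those of $\cO(k)^{\oplus2}\ra\PP^1$, $k\in\ZZ$, relative to the fiber over $\infty$ (the cap), or to the fibers over $0$ and $\infty$ (the tube).
\item The contribution to $(\PP^3,\PP^2)$ of a fixed cycle with no component in $\PP^2$.
\end{enumerate}
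\end{Thm}

We explain how to read this in the references. The cap with $k=0$ is treated in \cite[Section 3]{PP2}. Gluing such caps to the other geometries in (1) gives toric threefolds without boundary, covered by \cite[Theorem 7]{PP1}. The caps can be removed again, by induction on the number of insertions, because their descendent matrix has maximal rank (see the first paragraph of the proof of Lemma \ref{rank}). By capped localization, (2) is a sum of products of three tubes and the capped descendent vertex of \cite[Theorem 8]{PP1}.

\subsection{Caps}\label{caps}

Suppose an open subset of $\cX$ is an affine plane bundle $A\ra Q$ over a family of nonsingular curves, and the cycles in $U$ are finite of degree $m$ over $Q$. Suppose the fiber $F$ over a section $x=0$ is a component of the boundary. Let $N_0$ be the vector bundle of translations of $F$, and $T_0$ the tangent line of $Q$ along the section.

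Given $k\ge0$ and a section $\phi$ of $A$ modulo $x^k$, define $\cX^{(k)}$ by the substitution
\[ y=\phi(x)+x^ky''. \]
It replaces $F$ by a new fiber $F''$, which we do not include in the boundary. The cycles of $\cX^{(k)}$ over $U$ form a closed subset of $U$. Let $j$ be the inclusion, and let $f$ forget the contact points on $F$.

\begin{Lemma}\label{cap}
Let $\tau_I$ be a product of insertions on $\cX$ indexed by $I$, and let $\sigma$ be a monomial in the $\tau_l([F''])$. Then
\[ j_*Z(\cX^{(k)};\tau_I\sigma)=\sum_{J\subset I}\sum_\rho K_{J,\sigma,\rho}\cap f_*Z(\cX;\tau_{I\setminus J})^\rho, \]
where $\rho$ runs over the partitions of $m$, giving the contact along $F$, and $K_{J,\sigma,\rho}\in H^*(B)\otimes\KK$. The classes $K_{\emptyset,\sigma,\rho}$ are universal polynomials in the Chern classes of $N_0$ and $T_0$.

For $k\ge1$ the same holds with $F''$ in the boundary, if $\sigma$ is replaced by a contact partition along $F''$ and $j$ forgets its points.
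\end{Lemma}

\begin{proof}
Pull $A$ back to the blowup of $Q\times\Af^1$ at $(0,0)$, and make the substitution along the proper transform of $0\times\Af^1$. With the rest of $\cX\times\Af^1$ this gives a nodal family whose fiber over $1$ is $\cX^{(k)}$. Its fiber over $0$ is the union along $F$ of $\cX$ and a bundle of caps or tubes $\cO(-k)^{\oplus2}$.

The space of cycles is closed in $U\times\Af^1$. So the restrictions of its class to $0$ and $1$ have the same image in $U$. Apply (b) and (c) at $0$. The class of the cap or tube, pushed forward to $(\Af^2)^{\ell(\rho)}$, lies in a free module of rank one over $H^*(BGL_2\times B\Gm)$. It is therefore good by Theorem \ref{toric}.
\end{proof}

For labeled families the same proof works over any base and with any $b$.

\begin{Lemma}\label{rank}
Specialize the Chern roots of $N_0$ to $(w,w)$ and $c_1(T_0)$ to $p$, where $p>0$ and $w>kp$. Then the matrix $(K_{\emptyset,\sigma,\rho})$ has rank equal to the number of partitions $\rho$.
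\end{Lemma}

\begin{proof}
We compute with pairs. For $k=0$ the space of lowest Euler characteristic is $\mathrm{Hilb}^m(\Af^2)$. The monomials $\sigma$ span the ring generated by the Chern classes of its tautological bundle, which is its whole equivariant cohomology (\cite{ES}). So the lowest term in $q$ already has maximal rank.

For $k\ge1$ the cap is the composite of the tube $\cO(-k)^{\oplus2}$ with a trivial cap of fiber weight $w-kp$. The composite of the tubes $\cO(-k)^{\oplus2}$ and $\cO(k)^{\oplus2}$ is the trivial tube, which acts as the identity. In both tubes the fiber weights over $0$ and $\infty$ are $w$ and $w-kp$, in some order. These are positive, so the only cycle fixed by our one-parameter subgroup is $m$ times the zero section. Hence both localized tubes are regular at the specialization, and they remain inverse to each other.
\end{proof}

\subsection{The Complexity of a Cycle}\label{complexity}

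The {\em multiplicity} of a cycle at an interior point is the usual one. At a boundary point or a node it is the local intersection number with the boundary, or with the double locus on either branch.

Suppose $z_0$ has multiplicity $m$ at a point. If the point is interior, choose the projection to $Q$ general. Near this point, each cycle close to $z_0$ consists of $m$ sheets $y_1,...,y_m$ over $Q$. That is, it is a holomorphic map $Q\ra\mathrm{Sym}^m\Af^2$. It is determined by its center of mass $\bar y$ and the elementary symmetric tensors
\[ c_d=e_d(y_1-\bar y,...,y_m-\bar y),\qquad 2\le d\le m. \]
These depend holomorphically on the cycle.

Now fix $m\ge1$ and assume that all multiplicities in $U$ are at most $m$. Let $C(z)$ be the union of the components of $z$ with coefficient $m$. On each local branch of the fiber it is nonsingular, and transverse to the boundary and the double locus. It meets the rest of $z$ only at its {\em ends}, the nodes at which it has just one branch. Let $P(z)$ consist of these ends and the isolated points of multiplicity $m$.

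At a point of $P(z)$, call a branch of $Q$ {\em free} if the $c_d$ do not all vanish on it. Its {\em slope} is
\[ \kappa=\min_d\ \mathrm{ord}(c_d)/d\ \in\ \tfrac1{m!}\ZZ_{>0}. \]
It is the largest order to which all the sheets approach one nonsingular transverse arc, so it is independent of coordinates. At an interior point $\kappa\ge1$, with equality exactly when the tangent cone is not a single line. In that case we call the point {\em ordinary}.

Fix a line bundle $L$ on $\cX$ with positive degree on every component of every $C(z)$. It will be pulled back to all families derived from $\cX$. Define the {\em complexity}
\[ \nu(z)=\Big(\deg_LC(z),\ \ \sum\kappa,\ \ -\#P(z),\ \ n_1+2n_2\Big), \]
ordered lexicographically. The sum is over all free branches, and $n_1$, $n_2$ count the boundary points and the nodes in $P(z)$. The possible values are well ordered, since $\#P(z)\le m!\sum\kappa$.

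\begin{Lemma}\label{usc}
\begin{enumerate}
\item The function $\nu$ is upper semicontinuous.
\item Where $\nu$ is maximal, the $C(z)$ form a flat family, and the $P(z)$ form a finite \'etale family with locally constant types and slopes.
\item Separating branches at nodes does not increase $\nu$. It decreases $\nu$ if one of these nodes lies in $P(z)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The function is constructible. Let $z$ tend to $z_0$. Any limit of the $C(z)$ is a reduced subcurve of $C(z_0)$, so the first entry is semicontinuous. If it is constant, then $C(z)$ tends to $C(z_0)$, the ends persist, and $P(z)$ lies near $P(z_0)$.

Near a point of $P(z_0)$ put $G=\sum_dl_d(c_d)^{m!/d}$, with general linear forms $l_d$. For $z_0$ this function vanishes to order $m!\kappa$ on each free branch. For $z$ it vanishes at least to the corresponding orders at the points of $P(z)$. The number of its zeros is conserved, so the second entry is semicontinuous.

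If that too is constant, every point of $P(z_0)$ is a limit of points of $P(z)$, which handles the third entry. If the third is constant, the points correspond bijectively. This handles the fourth, as the boundary and the double locus are closed and disjoint.

When all entries are constant, the types agree. So do the slopes, each being semicontinuous. Locally $C(z)$ is the graph of $\bar y$, and (2) follows.

In (3) the first two entries do not change. An isolated node becomes two boundary points, an end becomes one boundary point, and other nodes contribute nothing.
\end{proof}

\subsection{Centers and Blowups}\label{centers}

A {\em twisted family} is defined like a nodal family, except that $\cX$ may be a relative Deligne-Mumford stack, with the further local models
\[ [\{x_+x_-=s\}\times\Af^2\,/\,(\ZZ/r)],\qquad \zeta\cdot(x_+,x_-,y)=(\zeta x_+,\zeta^{-1}x_-,\zeta^jy). \]
Multiplicities are computed in these charts. The point $x_\pm=y=0$ is {\em bad} if $j\not\equiv0$ modulo $r$. Away from bad points, the coarse space is a nodal family with the same multiplicities.

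Let the base $T$ be flat over $\Theta$. Suppose that $s=t^{p_++p_-}s'$ at a node. Give $(x_+,x_-,y,t)$ the weights $(p_+,p_-,w,1)$, where $p_\pm\ge0$ and $w\ge1$. The stacky weighted blowup has the chart
\begin{equation}\label{chart1}
x_\pm=t^{p_\pm}x'_\pm,\qquad y=t^wy',\qquad x'_+x'_-=s'.
\end{equation}
If $p_+>0$ it also has the chart
\begin{equation}\label{chart2}
x_+=\xi^{p_+},\qquad x_-=\xi^{p_-}\eta^{p_++p_-}s',\qquad y=\xi^wy',\qquad \xi\eta=t,
\end{equation}
modulo $\ZZ/p_+$, and similarly if $p_->0$. By {\em the blowup} we mean the union of these charts with the complement of the exceptional divisor. It is again a twisted family. At other points the same formulas apply, with $x_+=x$ and without $x_-$.

A {\em center} is a closed substack $\Gamma\subset\cX_0$, flat and proper over $T_0$, with weights $p\ge0$ on the branches at its nodes and boundary points. We require that in suitable coordinates it is cut out by $t$, $y$, and the coordinates of the branches of positive weight. We also require that $t^{p_++p_-}$ divide $s$.

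We blow up a center with $w=1$. This is independent of coordinates, since $x_\pm$ and the boundary coordinate are well defined up to units. The exceptional divisor is an affine plane bundle $A\ra\widehat\Gamma$ over a proper twisted curve.

Each branch of positive weight gives a point $\xi=\eta=0$ of $\widehat\Gamma$, called a {\em tip}. At a boundary point, or at a node with $s'=0$, this tip compactifies an affine line with coordinate $x'$, called a {\em tail}. A section of $A$ is again a center, with weight $1$ on $\xi$ at each tip. Blowing it up does not change $\widehat\Gamma$.

We also blow up finite sets of interior points given modulo $t^p$, that is, ideals $(x,y,t^p)$. This attaches a {\em bubble} $\PP^3$ along its plane at infinity, with $s=t^p$.

By Lemma \ref{moduli}, each kind of blowup has a universal base, which is isomorphic to $T$ where $t\ne0$.

\subsection{Degeneration along the Worst Locus}\label{degeneration}

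Keep the setting of subsection \ref{complexity}. Suppose the maximum $\nu_0$ of $\nu$ is nonzero, and let $S\subset U$ be the closed locus where it is attained. Choose an integer $a\ge1$ for which the following weights are integers, for all free branches of all $z\in S$:
\[ p=\begin{cases} a/\kappa&\text{at a boundary point or a node,}\\ a/(\kappa-1)&\text{at an interior point with }\kappa>1,\\ 1&\text{at an ordinary point.}\end{cases} \]

First modify the family over $S\times\Theta$ as follows.
\begin{itemize}
\item For each slope in turn, blow up the interior points of $P(z)$ with that slope, modulo $t^p$. If $\kappa>1$, the limit of $z$ in the bubble is $m$ times a line. We call the affine part of this line a tail as well. The line has an end of slope $\kappa-1$, to which we give the weight $p$.
\item Blow up the center formed by these lines, by $C(z)$, and by the boundary points and nodes in $P(z)$, with the weights $p$ on the free branches.
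\item Blow up the support of the limit cycle in the newest exceptional divisor, $a-1$ times in succession.
\end{itemize}

In coordinates with $\bar y=0$ every center is given by the vanishing of the current $y$. At the end we have $y=t^ay'$ along $C(z)$, and near a point of $P(z)$ we have
\begin{equation}\label{scale}
x=t^px',\qquad y=t^{p\kappa}y',\qquad c_d'(x')=t^{-dp\kappa}c_d(t^px').
\end{equation}
Before the last step the power of $t$ dividing $y$ is smaller, so the $c'_d$ on $\widehat\Gamma$ vanish at $t=0$. This shows that the supports above are indeed sections. After the last step the limit is given by the terms of $c_d$ of order exactly $d\kappa$. We call it the {\em cone} of $z$.

Now perform the same sequence of blowups universally, starting from $B\times\Theta$. At each step keep only connected components of the space of centers which meet the centers just described, shrunk to finite type. We obtain an integral stack $\wt B$, a twisted family $\wt\cX\ra\wt B$, and a morphism $S\times\Theta\ra\wt B$. Where $t\ne0$ the family is $\cX\ra B$.

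Let $A\ra\widehat\Gamma$ be the last exceptional divisor. Let $\wt U$ consist of the cycles of $\wt\cX$ which have image in $U$ and, if $t=0$, satisfy the following open condition. They have degree $m$ over $\widehat\Gamma$, degree $m$ in the bubble of each ordinary point, and no other exceptional component.

\begin{Prop}\label{theta}
\begin{enumerate}
\item On $\wt U$ the multiplicities are at most $m$, and less than $m$ over the tips. We have $\nu\le\nu_0$. If $z'\in\wt U$ has image $z$, then $C(z')$ is isomorphic to a subcurve of $C(z)$.
\item The locus $\wt S\subset\wt U$ where $\nu=\nu_0$ is $S\times\Theta$.
\item We have $\wt U_0=[\cK/\Gm]$, where $\cK\ra S$ is representable and its fixed locus is the section of cones.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $z'\in\wt U_0$ have image $z$. The $m$ sheets of $z'$ over a tip continue into $m$ sheets of $z$. By (\ref{chart2}) these approach a nonsingular arc to order at least $a/p$. So $z$ has multiplicity $m$ along the image of the centers, and its slopes are at least those encoded in the weights.

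The numerical data of the centers are those of a point of $S$, and $\nu(z)\le\nu_0$. It follows that $z\in S$, that the centers cover its whole locus of multiplicity $m$, and that the slopes are exactly the encoded ones. In particular the $m$ points of $z'$ over a tip do not all coincide. Neither do its points at infinity in an ordinary bubble.

The remaining points of multiplicity $m$ are found as follows. In an ordinary bubble there is at most one, and then the cycle is a union of lines through it. In $A$ they lie over common zeros of the tensors $c'_d$, which do not all vanish at any tip. So $C(z')$ is a subcurve of $C(z)$. It is all of $C(z)$ only if $s'=0$ at the ends and the $c'_d$ vanish on $C(z)$.

Assume that this is so. On a tail, $c'_d$ is a polynomial of degree at most $d\kappa$, with equality for some $d$. So the slopes on the tail add up to at most $\kappa$. If they add up to $\kappa$ and come from a single point $x_0$, each $c'_d$ is a multiple of $(x'-x_0)^{d\kappa}$, or zero if $d\kappa\notin\ZZ$. Over an isolated node with $s'\ne0$, the $c_d'$ are Laurent polynomials. There the slopes add up to at most $\kappa_++\kappa_-$, and all the points are interior.

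Comparing the four entries in turn gives $\nu(z')\le\nu_0$, which proves (1). Equality requires $s'=0$ at all nodes of $P(z)$, and $x_0=0$ on all tails over nodes and boundary points.

Next let $z'\in\wt U_0$ be any cycle with $s'=0$ at the nodes of $P(z)$. By Lemma \ref{moduli} (3) we may translate in the bubbles. Arrange that each line passes through the origin and, if $\nu(z')=\nu_0$, that the point of multiplicity $m$ lies over the origin. Apply Lemma \ref{moduli} (2) to the $a$ steps in succession. As the section use the next center, and at the last step use the center of mass of $z'$. Their values at the tips are determined by $z$.

We conclude that $z'$ lies over the same point of $\wt B$ as the cone of $z$, and has the same center of mass. It also has the same values over the tips. If $\nu(z')=\nu_0$, it is therefore the cone. In any case the rescaling (\ref{scale}) contracts it to the cone.

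The morphism $\wt U\ra U\times\Theta$ is representable. Indeed, take an automorphism over this base which preserves $z'$. It translates the bubbles trivially, because no translation preserves a nonconstant $c'_d$, or a cycle with two distinct points at infinity. It then preserves all the sections used above, so it is trivial by Lemma \ref{moduli} (2).

Thus $\wt S\ra S\times\Theta$ is representable and has a surjective section, which proves (2). At a fixed point of $\cK$ the functions $s'$ at the nodes of $P(z)$ vanish, as they have nonzero weight. So the point is contracted to the cone, and equals it. This proves (3).
\end{proof}

\subsection{The Inductive Step}\label{step}

In this subsection and the next we assume Theorem \ref{family} whenever all multiplicities are less than $m$.

A {\em local curve} is an affine plane bundle $A\ra C$ over a family of connected prestable marked curves, with ordered branches at the nodes and a relatively ample line bundle. The base is arbitrary. The boundary consists of the fibers over the markings, the labels are the nodes and markings, and the cycles are those of degree $m$ over $C$. We say that a local curve is good if $Z(A)\cap b$ is good after every base change and for every $b$.

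\begin{Prop}\label{induction}
Suppose the multiplicities in $U$ are at most $m$. Then $Z(\cX;\tau)$ is good in each of the following situations.
\begin{enumerate}
\item Every $C(z)$ is empty.
\item We have $\tau=1$. Every connected component of every $C(z)$ has at most $c$ irreducible components, and contains an end or a boundary point. Local curves with at most $c$ components and at least one marking are good for $\tau=1$.
\item All local curves are good, for all insertions.
\end{enumerate}
\end{Prop}

\begin{proof}
We treat (1) first and then (2) and (3), each by induction on $\nu_0$. The conditions on $C(z)$ are open, and they are inherited by $\wt U$ and by cuts. If $\nu_0=0$, the multiplicities are less than $m$ and we are done.

Otherwise form $\wt\cX$ and $\wt U$. Lemma \ref{untwist} gives a nodal family $\cX'$ and a proper morphism $U'\ra\wt U$. The change takes place over the bad points, where the multiplicities are less than $m$, so it preserves $\nu$. Let $\delta$ be the defect of the pushforward of $Z(\cX')$ to $\wt U^\mu$. Its restriction to $t\ne0$ is the defect of $Z(\cX)$, so it suffices to show $\delta=0$.

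By induction $\delta$ vanishes away from $\wt S$. By Proposition \ref{theta} (2) it is the image of a class
\[ \delta_S\in H(S^\mu\times\Theta)\otimes R/\KK=H(S^\mu)[h]\otimes R/\KK. \]
Restriction to $t=0$ is an isomorphism on this group.

Pass to the finite \'etale cover of $\wt B_0$ which numbers the points of $P(z)$. This is injective on homology, and we treat its connected components separately. We also treat separately each distribution of the parts of $\mu$ among the boundary fibers of tails and the rest of the boundary. Let $f$ forget the contact points on these fibers. It loses no information on $\wt S_0$.

Call a homogeneous class $e\in H^*(\wt B_0)\otimes\KK$ {\em monic} if its restriction to $\{z\}\times B\Gm$ is nonzero for every $z\in S$. We claim that there is a monic $e$ with
\begin{equation}\label{kill}
e\cap f_*t^!\delta=0.
\end{equation}
Granting this, Proposition \ref{theta} (3) and Lemma \ref{inject} give $e\cap\delta_S=0$. As a polynomial in $h$, the class $e$ has leading coefficient in $\KK^*$. Hence $\delta_S=0$.

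It remains to prove (\ref{kill}). By Proposition \ref{cut} it is enough to prove the same statement for the defect of each cut $\cY$ of $\cX'$ along $t=0$. We may restrict to a neighborhood of the cycles of $\cY$ which glue to cycles in $U'$.

\medskip

{\em Case 1: $P(z)$ contains a node.} The corresponding $s'$ is a section of a line bundle whose first Chern class $e$ is monic. If $s'$ vanishes on the base of $\cY$, the node has been separated. By Proposition \ref{theta} and Lemma \ref{usc} (3), the complexity is then less than $\nu_0$, so $Z(\cY)$ is good. Otherwise the same applies to every cut of $\cY$ along $s'=0$, and $e\cap Z(\cY)$ is good by Proposition \ref{cut}.

\medskip

{\em Case 2: $P(z)$ contains no node.} Then $\cY$ is the disjoint union of local curves coming from $C(z)$, of $(\PP^3,\PP^2)$-bundles coming from the ordinary points, and of a remainder $\cR$ which contains the tails. By (b) we may treat the three kinds separately and multiply the resulting classes $e$. The local curves are good by hypothesis.

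For $(\PP^3,\PP^2)$ work equivariantly for the maximal torus of $GL_3$. The fixed locus of the scalars in the space of cycles with contact points is $(\PP^2)^\ell$. Invert the characters which are nontrivial on the scalars. The equivariant homology then becomes that of $(\PP^2)^\ell$, which is torsion free. So Theorem \ref{toric} (2) shows that a product of such characters annihilates the defect. The product of its conjugates under the Weyl group is a characteristic class, and it is monic by (\ref{scale}).

If $\cR$ has no tails, its multiplicities are less than $m$. Otherwise choose an origin on each tail coming from an interior point, and add the fiber over it to the boundary. Call the result $\cR^+$. On a tail of slope $\kappa$ let $k$ be the integer with $k<\kappa\le k+1$, and choose a section $\phi$ modulo $x'^k$. These choices form an affine bundle over the base, so they do not affect homology. Let $\cR^{(k)}$ be the result of applying the construction of subsection \ref{caps} on all tails.

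On a tail of $\cR^{(k)}$, the tensors are $c'_d/x'^{kd}$ and have degree at most $d(\kappa-k)\le d$. So the tail carries at most one point of multiplicity $m$, which is ordinary, and it carries none unless $\kappa$ is an integer. Hence $\cR^{(k)}$ is in situation (1).

If we are proving (1), we must check that the complexity has dropped. The sum of the slopes drops, unless $P(z)$ consists of boundary points of slope $1$ and each has become an ordinary point. In that event the last entry drops. Thus $Z(\cR^{(k)})$ is good, for all insertions.

By (\ref{scale}) the weights of $T_0$ and $N_0$ on a tail are $p$ and $p\kappa>kp$, up to a common sign. By Lemma \ref{rank}, the tensor product over the tails of the matrices $(K_{\emptyset,\sigma,\rho})$ has a monic maximal minor $e_1$. Take defects in Lemma \ref{cap} and use Cramer's rule. By induction on $|I|$, the class
\[ e_1^{|I|+1}\cap f_*Z(\cR^+;\tau_I)^\rho \]
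is good for all $\rho$. Finally, Lemma \ref{cap} with $k=0$ and $\sigma=1$ removes the boundary fibers which we added. So a power of $e_1$ serves for $\cR$.
\end{proof}

\subsection{Local Curves and Proof of Theorem \ref{family}}\label{local}

\begin{Prop}\label{localcurves}
All local curves are good.
\end{Prop}

\begin{proof}
Suppose first that $\tau=1$ and that there are $r\ge1$ markings. We use induction on a bound $c$ for the number of components of $C$. The stack of such local curves is nonsingular, and its general curve is nonsingular. By (a) it is enough to show that $Z(A)$ is good over any connected open substack $B$ of finite type.

Let $N$ be the vector bundle of translations of $A$. Let $S\subset U$ consist of the cycles which are $m$ times a section. An affine bundle with a section is a vector bundle, so $S$ is a nonsingular stack of triples $(C,L,N)$. Put
\[ v=\deg N+2-2g-r. \]
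Then $\dim S=\dim B+\chi(N)=\dim B+v+r$. The class $Z(A)^\mu$ has complex dimension $\dim B+mv+\ell(\mu)$, and $\ell(\mu)\ge r$.

If $m=1$, then $U=S$ and the two dimensions agree. On each component of $S$ the class is a scalar multiple of the fundamental class. The scalar can be computed equivariantly from a split bundle on a nonsingular curve. There it is good by \cite{BP, OP} and \cite[Section 5]{MPT}.

Let $m\ge2$. For $z\notin S$ the curve $C(z)$ is a proper subcurve of $C$. Its connected components have ends, and have fewer than $c$ irreducible components. By Proposition \ref{induction} (2), the defect comes from a class $\delta_S$ on $S$. If $v>0$ then $\delta_S=0$, because its dimension exceeds that of $S$.

For arbitrary $v$, let $o$ be the first marking and choose $k\ge1$ with $v+2k>0$. Let $A^+$ be the pushout of $A$ along $N\ra N(ko)$. It is good, by the case just settled. It has a natural section over $ko$, for which $A=(A^+)^{(k)}$. By the last assertion of Lemma \ref{cap}, the image of $\delta_S$ in the space $U^+$ of cycles of $A^+$ is zero.

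Using the center of mass, a point of $U^+$ is a triple $(C,L,N)$, a cycle in $N(ko)$ with center of mass zero, and a section of $N(ko)$ over $ko$. Scaling acts on these data over the stack of triples, with fixed locus $S$. Pulling back along the morphism $S\times B\Gm\ra S$ which twists $N$ gives the quotient by this action. (We take $B$ to be defined by open conditions on $(C,L,N)$, as we may.) So Lemma \ref{inject} gives $\delta_S=0$.

Now allow insertions, and use induction on their number. Let $\pi:C\ra B$ be the projection. Let $C'\ra C$ be the family obtained by adding a point $o$, with a rational component inserted where $o$ meets a node or a marking. Let $A'$ be the pullback of $A$, and let $F$ be its fiber over $o$, not included in the boundary.

An expansion of $C'$ is an expansion of $C$ together with a nonspecial point. Hence the space of pairs on $A'$ is the universal expanded curve over the space of pairs on $A$. Likewise, maps to $A'$ which send a given marking into $F$ are the same as maps to $A$. Both identifications respect the obstruction theories. Since $H^*(A)=H^*(C)$, we obtain
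\[ Z(A;\tau_l(\gamma)\tau')\cap b=\pi_*\big(\gamma\cap Z(A';\tau_l([F])\tau')\cap\pi^*b\big). \]
By Lemma \ref{cap} with $k=0$, the right side is a $\KK$-linear expression in the classes of $A'$ relative to $F$, with insertions taken from $\tau'$. These are good by induction.

Finally, suppose there are neither markings nor insertions. Inserting $\tau_0(c_1(L))$ multiplies the class by $m\deg L\ne0$, and we are in the previous case.
\end{proof}

\noindent{\em Proof of Theorem \ref{family}.}
The multiplicities in $U$ are bounded by some $m$, and we use induction on $m$. For $m=0$ there is only the empty cycle. Then both series are $[B]$ if $\tau=1$, and zero otherwise. For $m\ge1$ take $L$ ample, and combine Proposition \ref{localcurves} with Proposition \ref{induction} (3). \hfill$\Box$

\subsection{Proof of Theorem \ref{main}}

Fix an ample line bundle on $X$, and let $M$ be its degree on $\beta$. Take J. Li's standard family of expansions of $(X,D)$ over $[\Af^M/\Gm^M]$ (\cite{Li1}). It is projective and labeled. Where exactly the coordinates $i_1<...<i_k$ vanish, its fiber is a chain $X\cup P_1\cup...\cup P_k$.

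Let $U$ be the open set of cycles of class $\beta$ whose degree on $P_j$ is $i_{j+1}-i_j$, where $i_{k+1}=M+1$ and the line bundle is pulled back from $X$. Thus $U$ parameterizes, once each, the cycles on expansions for which no $P_j$ contains only fibers. It is a proper Deligne-Mumford stack. Indeed, after base change a family of cycles over a punctured disc has a unique minimal expansion in which its limit has no component in the double locus or the boundary. This is the first step of the valuative criteria in \cite{Li1, LW}.

A relative stable map or pair determines a point of $U$, by contracting the components of its target on which it has degree zero. This identifies the usual relative moduli spaces with those of subsection \ref{families}. Our stack of expansions is \'etale over the usual one, so the virtual classes agree. Our diagonal condition is the pullback of $\wt\Delta\subset X_D^{[l]}$.

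Multiply the base by $X^n$, and take for the $i$-th cohomology class the pullback of the diagonal between $X$ and the $i$-th factor. These classes are even. Apply Theorem \ref{family}, and push forward to $D^\ell\times X^n$. Pairing with $\gamma_1\otimes\cdots\otimes\gamma_n$ and the weights of $\mu$ gives both assertions, including the signs in (\ref{bar}). \hfill$\Box$

\subsection{Technical Lemmas}\label{lemmas}

The first lemma is an instance of the invariance of virtual classes under logarithmic modifications. We follow the argument of \cite{AW, Ra, MR1}.

\begin{Lemma}\label{indep}
The class $Z(\cX)$ does not depend on the labeled model.
\end{Lemma}

\begin{proof}
By (a) we may assume that two models have the same nonsingular base, on which each $s$ is a monomial. Their stacks of expansions $\mathfrak E_1$, $\mathfrak E_2$ are then toroidal and birational. Let $P_1$, $P_2$ be the spaces of pairs.

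Fix a point of $P_1$, and let $\sigma$ be the corresponding cone of $\mathfrak E_1$. Each node or boundary point of $\cX$ on the cycle gives an interval or a half-line. The components of the expansion over that point have positions in it, which are linear functions on $\sigma$. Call a position {\em essential} if the pair is not pulled back, near that point, from the contraction of the component.

The essential positions determine the stable expansion of the second model. Its positions are piecewise linear functions on $\sigma$. Subdivide $\sigma$, and refine its lattice, so that the positions of both expansions are linear, integral and totally ordered in each interval. This is compatible with generization. So it defines a modification $P_{12}\ra P_1$ which is locally the pullback of a proper birational toric morphism to $\mathfrak E_1$.

Over $P_{12}$ the two expansions have a common refinement, and the pullback of the pair descends to the second expansion. Thus $P_{12}$ parameterizes pairs together with both expansions, and it is a modification of $P_2$ of the same kind.

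The contractions $\rho$ from the common refinement satisfy $R\rho_*\cO=\cO$. Hence the two obstruction theories have the same pullback to $P_{12}$, and so do the descendents. By the pushforward formula (\cite{HW}), the virtual class of $P_{12}$ maps to those of $P_1$ and $P_2$.

For maps use the logarithmic spaces of \cite{Ki}, which give the same classes as J. Li's (\cite{AMW}). Call a position essential unless the map is there a union of unmarked covers of fibers, totally ramified at the two ends and unramified elsewhere. The same construction applies. Both obstruction theories are given by the pullback of $T^{\log}$. Only unmarked cylinders are inserted, so the cotangent lines and the diagonal conditions are unchanged.
\end{proof}

In the next lemma $T$ is integral and flat over $\Theta$. Let $\cH\ra T_0$ be an open part, of finite type, of the space of weighted substacks $\Gamma$ as in subsection \ref{centers}, with no divisibility condition. Apart from the weights, it is locally closed in a Hilbert scheme.

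\begin{Lemma}\label{moduli}
\begin{enumerate}
\item There is an integral stack $T^\cH\ra T$, isomorphic to $T$ where $t\ne0$, with the following property. For a scheme $T'\ra T$ flat over $\Theta$, lifts to $T^\cH$ are the same as centers over $T'$ belonging to $\cH$.
\item Let $b$, $b'$ be points of $T^\cH$ over one point of $\cH$, with the same values of $s'$. Given sections of $A_b$ and $A_{b'}$ with the same values at the tips, there is a unique isomorphism $b\cong b'$ over $T$ which matches the sections.
\item The analogue of (1) holds for finite sets of interior points modulo $t^p$. Over a given set there is one point, and its automorphisms over $T$ are the translations of the bubbles.
\end{enumerate}
\end{Lemma}

Values at tips can be compared in (2). For weight $1$ a value is a tangent direction on the adjacent branch of $\cX$. For higher weight it must be the fixed point of the stabilizer.

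\begin{proof}
Locally $T=\mathrm{Spec}\,\Lambda$, and $\cH$ is defined in $\mathrm{Spec}\,\Lambda[v_1,...,v_l]$ by an ideal $I$ containing $t$. Take the spectrum of
\[ \Lambda[v]\big[\,I/t,\ s/t^{p_++p_-}\big]\subset\Lambda[v][1/t], \]
and divide by the action $v\mapsto v+tv'$ of $\mathbb G_a^l$. On an affine $T'$ flat over $\Theta$, the extensions of $v$ from $T'_0$ to $T'$ form a torsor under this action. So the quotient has the required property. That property determines it up to unique isomorphism, so the local quotients glue. This proves (1). In (3) we have $I=(t^p)$ and the action is $v\mapsto v+t^pv'$, which gives the assertion.

For (2), let $N$ be the normal bundle of $\Gamma$ in the directions $y$. Choose a finite set $\Sigma$ which contains the isolated points of $\Gamma$, and so many general points that no nonzero section of $N$ vanishes on $\Sigma$. For the $v_i$ we may take the $y$-coordinates of the center on transverse slices through $\Sigma$. Then $\mathbb G_a^l$ translates the fibers of $A$ over $\Sigma$ freely and transitively. After a unique translation, both sections vanish on $\Sigma$. It remains to show that $b=b'$ in the chart.

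Given $s'$, the point $b$ is determined by the linear form $g\mapsto(g/t)(b)$ on $I$, which we also call $b$. The difference $b-b'$ vanishes on $t$, and on $s$ at the nodes with a positive weight. So it defines a square-zero thickening $\cH^+$ of $\cH$ in the affine space, over which the universal center extends locally.

Write the center locally as $y=\phi_\alpha$. Extend each $\phi_\alpha$ over the affine space, with the values $v$ on the slices and the given tangent directions at the tips. We may assume that the overlaps avoid the nodes. On them the extensions differ by a cocycle $\phi_{\alpha\beta}$ with coefficients in $I$, and $A_b$ is glued by the translations $b(\phi_{\alpha\beta})$.

By the choice of tangent directions, the given section of $A_b$ is locally pulled back from $\Gamma$. So it exhibits $b(\phi_{\alpha\beta})$ as a coboundary of sections of $N$ vanishing on $\Sigma$. The same holds for $b'$. But $(b-b')(\phi_{\alpha\beta})$ is the obstruction to extending the center over $\cH^+$ with the values $v$. Hence the center extends, and $\cH^+\subset\cH$. This means $b=b'$.
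\end{proof}

\begin{Lemma}\label{untwist}
Let $\cX\ra B$ be a twisted family whose locus of bad points is finite and unramified over $B$, and let $U$ be given. There are a nodal family $\cX'$ over an integral stack $B'\ra B$ and a proper morphism $U'\ra U$ such that:
\begin{enumerate}
\item Over the part of $B$ without bad points, $B'=B$ and $U'=U$.
\item Away from the preimage of the bad points, $\cX'$ is the coarse space of $\cX\times_BB'$.
\item The multiplicities of a cycle over a bad point are at most the multiplicity of its image at that point.
\end{enumerate}
\end{Lemma}

\begin{proof}
Consider a bad point with $0<j<r$, at which a cycle has multiplicity $n\ge1$. Let $\lambda_+$ be the minimum of $j$ and the orders of its $n$ sheets $y_i$ with respect to $x_+$. Define $\lambda_-$ likewise, using $r-j$ and $x_-$. An equivariant change of coordinates moves the axis $y=0$ by an element of $(x_+^j,x_-^{r-j})$, so these numbers are well defined.

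Call $(n,\lambda_+,\lambda_-)$ the {\em type}. Types are well ordered lexicographically, and upper semicontinuous. We will lower the largest type that occurs. Once no cycle meets a bad point, we delete the bad points and take the coarse space.

Let $(n,\lambda_+,\lambda_-)$ be the largest type, and choose positive integers with $w=p_+\lambda_+=p_-\lambda_-$. Treat independently each local branch of the bad locus with $\lambda_+\le j$ and $\lambda_-\le r-j$. Make the flat base change $\Theta^2\ra\Theta$ given by $s=\epsilon^{p_++p_-}s'$. It is an isomorphism where $s\ne0$, so these base changes glue. Blow up by (\ref{chart1}) and (\ref{chart2}), with $\epsilon$ in place of $t$. The bounds on $\lambda_\pm$ make this independent of coordinates.

Keep the cycles over $U$ which, if $\epsilon=0$, have degree $n$ over the new curve. The image of such a cycle with $\epsilon=0$ has at least the largest type, hence exactly that type. Consider the chart (\ref{chart2}). If $\lambda_+=j$, the stabilizer acts trivially on $y'$ and there is no bad point. If $\lambda_+<j$, some sheet has $y'\ne0$ over the tip, so the bad point has multiplicity less than $n$. The other side is similar.

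For the chart (\ref{chart1}), expand the elementary symmetric tensors of the $n$ sheets as
\[ e_d=\sum_{i\ge0}e_{d,i}x_+^i+\sum_{i>0}e_{d,-i}x_-^i,\qquad 1\le d\le n, \]
and put $w_{d,\pm i}=dw-ip_\pm$. Near a cycle of the largest type, a point of the new space is a cycle $z\in U$ with numbers $\epsilon$, $s'$ and $e'_{d,i}$, for the finitely many indices with $w_{d,i}>0$, such that
\[ s=\epsilon^{p_++p_-}s',\qquad e_{d,i}=\epsilon^{w_{d,i}}e'_{d,i}. \]
These are taken modulo $\Gm$, and are subject to the closed condition that they define a map to $\mathrm{Sym}^n\Af^2$.

The type at the bad point of this chart is at most the largest type. Equality holds exactly when $s'$ and all the $e'_{d,i}$ vanish. Remove that locus. By the displayed equations, the remainder is locally finite over a weighted projective space over $U$. So it is proper over $U$, and its types are smaller.

The new bad locus is again finite and unramified over the base, and properties (1)--(3) are preserved at each step.
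\end{proof}

\begin{Lemma}\label{inject}
Let $\cK\ra S$ be representable, with an action of $\Gm$ over $S$ whose fixed locus is a closed section. Then $H(S\times B\Gm)\ra H([\cK/\Gm])$ is injective.
\end{Lemma}

\begin{proof}
Let $g:[(\cK\setminus S)/\Gm]\ra S$ be the projection. The kernel is the image of the boundary map. Up to a shift, this map is induced by a morphism of complexes
\[ Rg_*\omega\ra\bigoplus_{k\ge0}\omega_S\,h^k[-2k], \]
where $\omega$ denotes the dualizing complex. The relative stabilizers of $g$ are finite, so the source is bounded. Hence the components with large $k$ vanish, and the elements of the kernel have bounded degree in $h$. The kernel is stable under multiplication by $h$, so it is zero.
\end{proof}

\section{Some Consequences and Remarks}

\subsection{Stationary Descendents}
Let $D$ be empty, let $\mathsf p$ be the class of a point, and let the $\gamma_i$ be even classes of positive degree. For $\tau=\prod\tau_0(\gamma_i)\prod\tau_{k_j}(\mathsf p)$ the rule (\ref{bar}) reduces to its leading term, as in \cite[Corollary 1]{PP2}. So for every nonsingular projective threefold,
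\[ (-q)^{-d_\beta/2}\,\mathsf Z_{\mathsf P}(X;q\,|\,\tau)_\beta=(-iu)^{d_\beta}(iu)^{-\sum k_j}\,\mathsf Z'_{\mathsf{GW}}(X;u\,|\,\tau)_\beta. \]
In particular the right side is a rational function of $e^{iu/2}$.

\subsection{Families and Group Actions}
For a smooth projective family without boundary, the cycles of given degree are proper over $B$. Hence Theorem \ref{family} gives the descendent correspondence in $H(B)$. Taking $B=BG$ gives the equivariant correspondence for any linear algebraic group $G$ acting on a polarized threefold.

\subsection{Example}
The bad points of subsection \ref{centers} do occur. Consider the germs
\[ (y_1^2-x^3)(y_1^2-\lambda x^3)=y_2=0. \]
For every $\lambda$ they have multiplicity $4$ and slope $3/2$, so we may take $a=1$ and $p=2$. The fiber over the tip is $[\Af^2/\pm1]$, and the cone meets it at $y_1'=\pm1,\pm\sqrt\lambda$. For $\lambda=0$ two sheets pass through the bad point. Lemma \ref{untwist} lets us avoid any correspondence for orbifolds.

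\subsection{Remark}
We have not treated divisors $D$ with normal crossings, ideal sheaves, or the refinement of Theorem \ref{family} to Chow groups. The proof takes the toric correspondence as input, and it gives no formula for $\wt{\mathsf K}$.

\end{document}
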